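# The Conformal Types of Minimal Surfaces in $S^3$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every compact Riemann surface is a limit of Riemann surfaces of the same genus that admit conformal minimal immersions, without branch points, into the round 3-sphere. The main task is to satisfy the **periodicity conditions** on a surface with no symmetry, while keeping its conformal type near a prescribed one. We use Hitchin's description of minimal surfaces by families of flat connections, and build these families from Schrödinger equations of large frequency joined by Darboux transformations.

## 1. Introduction

We show that the closed minimal surfaces in $S^3$ realise a dense set of conformal types in every genus. Throughout, an immersion has no branch points.

Bryant [Br] proved that every compact Riemann surface can be conformally and minimally immersed in $S^4$; see Caniato [Can] for recent results in even-dimensional spheres. These arguments use twistor fibrations and do not apply to $S^3$. Carberry [Ca] asked which Riemann surfaces admit minimal immersions into $S^3$, and showed that a dense set of rectangular tori do so in each spectral genus. Our main result answers her question up to an arbitrarily small change of conformal structure.

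**Theorem (3.1).** *For each $g\ge1$, the Riemann surfaces that admit a conformal minimal immersion into $S^3$ are dense in the moduli space $\mathcal M_g$.*

For tori, density follows by taking covers of the Clifford torus. This device fails in higher genus, where an unbranched cover changes the genus. Many minimal surfaces of higher genus are known [La, KY, HHT, KKMS], but their constructions impose symmetry and leave no freedom to prescribe the conformal type. The theorem is false for embeddings, whose conformal types lie in a compact subset of $\mathcal M_g$ by Choi and Schoen [CS].

We now describe the picture that guides the proof. Kapouleas [Ka] built constant mean curvature surfaces from chains of spheres arranged along a graph, and Traizet [Tr] recast such constructions in the loop group method of [DPW]. We follow Traizet in solving the periodicity conditions by an implicit function argument for loops. For our problem there are two further difficulties.

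First, thin necks push the conformal type to the boundary of $\mathcal M_g$. We therefore wrap each neck many times around its axis, so that it fills a cylinder of bounded modulus.

Second, every neck in a chain of great spheres pulls, so a small configuration cannot be in equilibrium. In the equations this appears as the positivity in Riemann's bilinear relation. We cancel it by modifying each pair of pants at a value of the spectral parameter where its holonomy is reducible. Such modifications were used for $n$-noids by Kilian, Schmitt and Sterling [KSS]. Our holonomy coordinates are of Fock–Goncharov type [FG], and we evaluate them by the WKB method as in [GMN].

The theorem leaves several questions open.

1. Does some given surface, such as the Klein quartic, admit a minimal immersion into $S^3$? Our method does not decide this for any prescribed surface.
2. How much area is needed to come within a given distance of a given conformal type?
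3. Does the theorem hold for non-orientable surfaces?

Section 2 collects the facts we need about flat connections. Section 3 states the results and outlines the argument, and Section 4 contains the proofs.

## 2. Background: Families of Flat Connections

### 2.1. Minimal immersions

**Definition 2.1.** A *holomorphic family* on a compact Riemann surface $X$ consists of holomorphic $\mathfrak{sl}_2(\mathbb C)$-valued 1-forms $\xi_a(\lambda)$ on the sets of an open cover, related by a cocycle of holomorphic $PGL_2(\mathbb C)$-valued gauge transformations, such that

1. $\lambda\xi_a$ and the gauge transformations are holomorphic in $\lambda$ near the closed unit disc;
2. the residue of each $\xi_a$ at $\lambda=0$ is nilpotent and nowhere zero.

**Periodicity Conditions 2.2.** After conjugation by a real-analytic loop, the holonomy $h_\gamma(\lambda)$, $|\lambda|=1$, satisfies for every $\gamma\in\pi_1(X)$:

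1. $h_\gamma(\lambda)\in PSU(2)=SO(3)$;
2. $h_\gamma(\pm1)=1$;
3. the closed path $h_\gamma(e^{i\vartheta})$, $0\le\vartheta\le\pi$, is null-homotopic in $SO(3)$.

The next lemma is a form of the correspondence of [Hi, Uh, DPW].

**Lemma 2.3.** *If $X$ carries a holomorphic family satisfying Conditions 2.2, then it admits a conformal minimal immersion into $S^3$.*

*Proof.* On the universal cover, take solutions of $d\Phi_a=\Phi_a\xi_a$ that match under the gauge transformations and have holonomy $h$. By the Iwasawa decomposition [PS, Theorem 8.1.1], $\Phi_a=FB_a$ uniquely, where $F$ is a loop in $SO(3)$ with $F|_{\lambda=1}=1$ and $B_a$ extends holomorphically to the disc. Hence $F$ is independent of $a$, and $\gamma^*F=h_\gamma F$.

The form $F^{-1}dF$ is real on the circle and vanishes at $\lambda=1$. It has a simple pole at $0$, with residue conjugate to that of $\xi_a$. So
$$F^{-1}dF=\tfrac12(1-\lambda^{-1})A-\tfrac12(1-\lambda)A^*,$$
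where $A$ is a nilpotent, nowhere vanishing $(1,0)$-form. Therefore $f=F|_{\lambda=-1}$ is harmonic [Uh], with $f^{-1}df=A-A^*$, and it is a conformal immersion. It descends to $X$ by condition 2.

Restricting $F$ to the upper semicircle shows that $f_*\gamma$ is the class of the path in condition 3. So $f$ lifts to $SU(2)=S^3$. ∎

### 2.2. Darboux transformations and WKB estimates

Let $Q$ be nowhere zero, put $b=Q'/2Q$, and suppose that
$$y'+y^2+U^-+E_0Q=0,\qquad \tilde y=-y-b,\qquad \tilde y'+\tilde y^2+U^++E_0Q=0. \tag{2.1}$$
Then $U^+-U^-=2y'+b'-2yb-b^2$. Direct differentiation shows that the system
$$\psi'=y\psi+\sqrt Q\,\chi,\qquad \chi'=\tilde y\chi-(E-E_0)\sqrt Q\,\psi \tag{2.2}$$
takes solutions of $\psi''+(U^-+EQ)\psi=0$ to solutions of $\chi''+(U^++EQ)\chi=0$. It multiplies the Wronskian $W$ by $E-E_0$. We call this the *Darboux transformation at $E_0$* defined by $y$.

Now consider $\psi''+(k^2+kv)\psi=0$ for large $k>0$. Here $v$ is holomorphic, and bounded independently of $k$, on a fixed domain in the $\zeta$-plane. Call a solution *recessive* at a point if $\psi'/\psi=ik+O(1)$ there.

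**Lemma 2.4.** *Fix a path of horizontal and vertical segments along which $\operatorname{Im}\zeta$ does not increase.*

1. *A solution that is recessive at the start remains so, and $\log\psi$ changes by $i\int(k+v/2)\,d\zeta+O(1/k)$.*
2. *After a vertical segment of fixed length, such a solution has $\psi'/\psi=i(k+v/2)+O(1/k)$.*
3. *Along a horizontal path, the transport of $(\psi,\psi'/k)$ is the rotation through $\int(k+v/2)\,d\zeta$, up to $O(1/k)$.*

*The same holds with $\zeta$ replaced by $-\zeta$.*

*Proof.* In the Liouville–Green approximation [Ol, Chapter 6], the Volterra kernel is bounded along the path and the error-control term is $O(k^{-2})$. So there are solutions
$$\psi_\pm=e^{\pm i\int(k+v/2)}(1+O(1/k)),\qquad \psi_\pm'/\psi_\pm=\pm i(k+v/2)+O(1/k).$$
A recessive solution is a multiple of $\psi_++O(1/k)\psi_-$. The ratio $\psi_-/\psi_+$ stays bounded along the path and decays exponentially on vertical segments. ∎

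### 2.3. Pairs of pants

Suppose $M_1M_2M_3=1$ in $SL_2(\mathbb C)$ and $M_j\varphi_j=\mu_j\varphi_j$, where the $\varphi_j$ span distinct lines. Scale them so that $\varphi_3=\varphi_1+\varphi_2$. In the basis $\varphi_1,\varphi_2$ one finds
$$M_1=\begin{pmatrix}\mu_1&\mu_1^{-1}-\mu_3/\mu_2\\0&\mu_1^{-1}\end{pmatrix},\qquad M_2=\begin{pmatrix}\mu_2^{-1}&0\\ \mu_1/\mu_3-\mu_2&\mu_2\end{pmatrix}. \tag{2.3}$$
If $\mu_1\mu_2\mu_3=1$ and all $\mu_j^2\ne1$, then $(1-\mu_2^{-2},\,1-\mu_1^2)$ is a common eigenvector, with eigenvalues $\mu_j^{-1}$.

Let two such pants be glued along their first boundaries, and denote the vectors of the second by $\bar\varphi_j$ (no conjugation is meant). Their *twist* is the projective invariant
$$t=W(\varphi_1,\bar\varphi_1)^2\,\frac{W(\varphi_2,\varphi_3)}{W(\varphi_1,\varphi_2)W(\varphi_3,\varphi_1)}\,\frac{W(\bar\varphi_2,\bar\varphi_3)}{W(\bar\varphi_1,\bar\varphi_2)W(\bar\varphi_3,\bar\varphi_1)}. \tag{2.4}$$
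If $t\neq0$ and $\mu_1^2\ne1$, then $\varphi_1$ and $\bar\varphi_1$ span the two eigenlines of $M_1$. Changing the gluing by $\operatorname{diag}(a,a^{-1})$ multiplies $t$ by $a^{\pm2}$. So in this situation the eigenvalues and twists of a pants decomposition determine the $PGL_2(\mathbb C)$-representation up to conjugation.

## 3. Statement of Results

**Theorem 3.1.** *For each $g\ge1$, the Riemann surfaces that admit a conformal minimal immersion into $S^3$ are dense in $\mathcal M_g$.*

**Corollary 3.2.** *Every smooth conformal structure on a closed oriented surface is a $C^\infty$ limit of conformal structures induced by minimal immersions into $S^3$.*

*Proof.* The sphere has only one conformal type. In positive genus, Theorem 3.1 gives density in Teichmüller space. Nearby points of that space are represented by smoothly nearby structures. ∎

For $g=1$, the covers of the Clifford torus give every modulus in $\mathbb Q(i)$. From now on $g\ge2$, and we approximate a special class of flat surfaces.

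Start with a sphere made of two triangles, and $g-2$ times subdivide a triangle into three. The dual graph $\Gamma$ is trivalent, with $2g-2$ vertices $P$ and $3g-3$ edges $e$. Let $u=(u_e)$ lie in a small open cone $\mathcal U$ about $\mathbf 1=(1,\dots,1)$. By erecting tetrahedra in succession, we realise the triangulation in $\mathbb R^3$ with edge lengths $u_e$, allowing self-intersections. The oriented sides of the triangles are vectors $F_{P,e}(u)$, analytic in $u$, with
$$|F_{P,e}|=u_e,\qquad F_{P,e}=-F_{P',e}\ \text{ for } e=PP',\qquad \sum_{e\ni P}F_{P,e}=0. \tag{3.1}$$
No two of the vectors at one vertex are parallel. We write $u_P=\sum_{e\ni P}u_e$.

For $c\in\mathcal U$ and $T>0$, take cylinders $(\mathbb R/c_e\mathbb Z)\times[0,T]$ with complex coordinate $\zeta$. At each vertex of $\Gamma$, glue the three corresponding boundary circles along a theta graph with edge lengths $(c_i+c_j-c_l)/2$. The twists in the cylinders are arbitrary. The result is a surface of genus $g$ with a quadratic differential $q=d\zeta^2$, whose zeros are simple and lie at the vertices of the theta graphs. We call it a *model surface* if
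$$T=3/\pi,\qquad c_e\in 2+12\mathbb Z\ \text{ for all } e.$$

Theorem 3.1 follows from the next two statements.

**Proposition 3.3.** *Model surfaces are dense in $\mathcal M_g$.*

**Theorem 3.4.** *Every model surface is a limit in $\mathcal M_g$ of surfaces that admit conformal minimal immersions into $S^3$.*

To prove Theorem 3.4 we construct equations $\psi''+(U+EQ)\psi=0$, with $U\approx k^2q$, on pieces of the surface, and join them by Darboux transformations. We compute their eigenvalues and twists as $k\to\infty$. We then let $E$ and the other parameters depend on $\lambda$. The periodicity conditions reduce to $3g-3$ real equations, whose limit has a nondegenerate zero at the model surface.

## 4. Proofs

### 4.1. Density of model surfaces

The argument is close in spirit to the equidistribution results of [DGZZ]. The diagonal flow is ergodic on the space of unit-area quadratic differentials with simple zeros, for a measure of full support [Ma, Ve]. So it suffices to approximate an $(X,q)$ whose forward orbit is dense.

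Let $Y$ be a unit-area surface built as in Section 3 with all $c_e$ equal. Triangulate it by saddle connections, including the edges of the theta graphs. Given $\epsilon>0$, there are arbitrarily large $t$ for which $Y'=\operatorname{diag}(e^{-t},e^t)(X,q)$ is $\epsilon$-close to $Y$.

Let $Y''$ have the horizontal edge coordinates of $Y'$ and the vertical ones of $Y$. It consists of horizontal cylinders arranged along $\Gamma$, with equal heights and nearly equal circumferences. The piecewise affine map $Y'\to Y''$ has the form $(x,y)\mapsto(x,\alpha x+\beta y)$, with $\alpha$ and $\beta-1$ of order $\epsilon$. Conjugation by $\operatorname{diag}(e^t,e^{-t})$ replaces $\alpha$ by $e^{-2t}\alpha$. Hence $Z=\operatorname{diag}(e^t,e^{-t})Y''$ tends to $(X,q)$ as $\epsilon\to0$, and a fixed triangulation of $(X,q)$ persists on $Z$.

Rescale $Z$ by a factor $K\asymp e^t$ so that its heights are $3/\pi$. The horizontal edge coordinates of the fixed triangulation range over a vector space defined by integer equations. The $c_e$ are independent integer linear functions on this space. So the set where all $c_e\in2+12\mathbb Z$ contains a translate of a fixed lattice, and we can reach it by a bounded change of the horizontal coordinates. The associated piecewise affine map preserves $y$ and has derivative $1+O(1/K)$. It therefore preserves the cylinders and their heights, and yields a model surface close to $X$. This proves Proposition 3.3. ∎

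### 4.2. Quadratic differentials

Fix a model surface $X_0$, and choose a bottom $P$ and a top $P'$ for each cylinder. Choose a base zero of $q$ on each theta graph, and a path $\gamma_e$ up each cylinder joining the base zeros.

For small $s\in\mathbb C^{3g-3}$, form $X_s$ by cutting each cylinder and regluing with a translation, so that $\int_{\gamma_e}d\zeta$ increases by $s_e$. The differential $q$ persists. For a holomorphic quadratic differential $R=R(\zeta)d\zeta^2$, put
$$A_e(R)=\oint R\,d\zeta,\qquad B_e(R)=\int_{\gamma_e}R\,d\zeta .$$

**Lemma 4.1.** *If $s=0$ and all $A_e(R)$ are real, then*
$$\sum_eA_e\operatorname{Im}B_e=\int|R(\zeta)|^2\,dx\,dy\ \ge\ T\sum_e A_e^2/c_e,$$
*with equality only if $R$ is a multiple of $q$.*

*Proof.* The edge periods $(A_i+A_j-A_l)/2$ are real. So $\operatorname{Im}\int R\,d\zeta$, measured from a base zero, is a single-valued harmonic function on each cylinder. It changes sign across each edge of a theta graph. In Green's formula the contributions from the two sides of these edges cancel, leaving $\sum A_e\operatorname{Im}B_e$.

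The inequality is Cauchy–Schwarz on horizontal circles. Equality forces $R(\zeta)$ to be constant on a cylinder. ∎

In particular $R\mapsto A(R)$ is injective, hence bijective, for $s=0$ and so for small $s$. Let $R_u$ be the differential on $X_s$ with $A(R_u)=u$. Note that $R_c=q$. For real $\tau$ and $u$, define on $X_{i\tau\mathbf 1}$
$$G_e(\tau,u)=\operatorname{Im}B_e(R_u)-\frac T2\Big(\frac{u_P}{c_P}+\frac{u_{P'}}{c_{P'}}\Big).$$

**Lemma 4.2.** *The restriction of $G$ to the slice $\sum u_e=\sum c_e$ has a nondegenerate zero at $(0,c)$.*

*Proof.* We have $G(\tau,c)=\tau\mathbf 1$, and $G$ is linear in $u$. By Cauchy–Schwarz, $u_P^2/c_P\le\sum_{e\ni P}u_e^2/c_e$. Lemma 4.1 then gives $\sum u_eG_e(0,u)\ge0$, with equality only if $u$ is a multiple of $c$. Suppose $G(0,\dot u)+\dot\tau\mathbf 1=0$ and $\sum\dot u_e=0$. Pairing with $\dot u$ gives $\dot u=0$, and then $\dot\tau=0$. ∎

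### 4.3. Joining the pieces

Let $k\in\pi/2+\pi\mathbb Z$ be large, so that $e^{ikc_e}=-1$. Fix $0<\rho<\min(1,\pi/\max c_e)$. All implied constants are independent of $k$.

In each cylinder mark the six *rings* $\operatorname{Im}\zeta=rT/7$, $r=1,\dots,6$. They cut $X_s$ into *pieces*: one pair of pants for each vertex and five annuli for each edge. Fix a projective connection $U_*$ on $X_s$, holomorphic in $s$. On each piece we consider the following equation for $(-\frac12)$-forms:
$$\psi''+(U+EQ)\psi=0,\qquad U=k^2q+U_*+kv_0,\qquad Q=kR_u. \tag{4.1}$$
Here $v_0$ is a bounded holomorphic quadratic differential on the piece, extending a fixed distance across the rings. Away from the zeros of $q$, Lemma 2.4 applies with $v=v_0+ER_u+O(1/k)$.

Let $M$ denote *minus* the transport around a cylinder in the flat coordinate. Changing to a planar coordinate on a pair of pants changes each boundary transport by a sign. So the three matrices $M$ of a pair of pants, suitably ordered, have product $1$. When working with one pair of pants, we take $\operatorname{Im}\zeta$ to increase away from its theta graph in each cylinder.

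**Lemma 4.3.** *Let $\varphi_1,\varphi_2,\varphi_3$ be solutions on a pair of pants, with $\varphi_j$ recessive along a horizontal circle in the $j$-th cylinder. Put $S_j=i\int(k+\frac12v_0+\frac12ER_u)\,d\zeta$, measured from the base zero. Then there are constants $C_j\neq 0$ such that*
$$\varphi_j=C_je^{S_j}(1+O(1/k))$$
*on that circle and on the vertical descents to the midpoints of the two adjacent edges. Moreover, up to a fourth root of unity,*
$$W(\varphi_i,\varphi_j)=2kC_iC_j(1+O(1/k)).$$

*Proof.* The first claim is Lemma 2.4(1). The form $R\,d\zeta$ is integrable at the zeros of $q$ for any holomorphic $R$, so we may base the integrals there. On the edge between cylinders $i$ and $j$ we have $S_i=-S_j$. In a common coordinate the two logarithmic derivatives there are $\pm ik+O(1)$. Evaluate the Wronskian at the midpoint. ∎

**Lemma 4.4.** *Suppose that $u$ is close to $c$ and that, on a horizontal circle, $\oint v_0\,d\zeta=O(1/k)$ and $M=1$ at $E=0$. Then the eigenvalues $e^{\pm i\theta}$ of $M$, and the logarithmic derivatives $y_E^\pm$ of its eigensolutions, are holomorphic for $|E|\le\rho$. They satisfy*
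$$\theta(0)=0,\qquad \theta=Eu_e/2+O(1/k),\qquad y^\pm_E=\pm ik+O(1).$$

*Proof.* At any point of the circle, $M$ is the rotation through $Eu_e/2$ up to $O(1/k)$, in the coordinates $(\psi,\psi'/k)$. By Rouché's theorem, $M_{12}$ has one zero in the disc and $(\operatorname{tr}M)^2-4$ has two. Since $M=1+O(E)$ and $\det M=1$, all these zeros are at $E=0$. So the eigenvalues are holomorphic, and so is $y^\pm_E=k(e^{\pm i\theta}-M_{11})/M_{12}$. The estimates hold on $|E|=\rho$, hence inside by the maximum principle. ∎

The next proposition is the main step.

**Proposition 4.5.** *There is $\delta_0>0$ such that for large $k$ there exist $v_0$ and numbers $E_P$, holomorphic on the polydisc*
$$|s|<\delta_0,\qquad |u-c|<\delta_0,\qquad |\varepsilon|<\rho/2,$$
*with the following properties.*

1. *The $v_0$ are uniformly bounded, and $\oint v_0\,d\zeta=O(1/k)$ on every horizontal circle.*
2. *At ring $r$, the lower and upper equations are related by a Darboux transformation at $E_r$, defined by a function $y=-ik+O(1)$ that is holomorphic in the parameters. Here $(E_1,\dots,E_6)=(E_P,\varepsilon,\varepsilon,\varepsilon,\varepsilon,E_{P'})$.*
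3. *At $E=0$ we have $M=1$ on every piece.*
4. *$1/E_P=Tu_P/2c_P+O(1/k)$. At $E=E_P$, the equation on the pants $P$ has a line of solutions invariant under holonomy. On each adjacent ring this line has logarithmic derivative $y$ if $P$ lies below the ring, and $\tilde y$ if $P$ lies above it.*

*Proof.* We use the Earle–Hamilton theorem [EH]: a holomorphic map from a ball in a Banach space into a smaller concentric ball has a unique fixed point. This fixed point is holomorphic in any parameters.

*Step 1: the equations at the rings.* At first we treat as further parameters a vector $a$ with $|a|<\delta_0$, and numbers $E_P$ with $|E_P-2\pi/3|<\rho/4$.

Centre $\zeta$ on a ring and put $\delta=T/40$. Consider the Banach algebra of series $f=\sum f_\nu e^{i\nu\zeta}$, $\nu\in(2\pi/c_e)\mathbb Z$, with norm
$$\|f\|=\sum(1+|\nu|)e^{\delta|\nu|}|f_\nu|.$$
Let $f^-$ be the part with $\nu<0$, and $f^+=f-f^-$. The unknowns are elements $\eta$ of this algebra, one for each ring, with $\|\eta\|<\delta_1\le1$. Put
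$$y=-i(k+E_r/2)+\eta,\qquad J=2y'+b'-2yb-b^2.$$
Here $b=R_u'/2R_u=O(\delta_0)$ and $\oint b\,d\zeta=0$.

Since $H^1(X_s,K^2)=0$, there is a piecewise holomorphic quadratic differential $\mathcal K$ whose jump across each ring is $J$. It is unique if its periods $A_e$ vanish below the first rings. It is then holomorphic in $s$, and linear and bounded in the jumps. Set $v_0=R_a+\mathcal K/k$. This is bounded. Since $\oint J\,d\zeta=O(1)$, it has $\oint v_0\,d\zeta=a_e+O(1/k)$ on every piece.

Call a function *wide* if it is holomorphic and $O(k\delta_0+1)$ on $|\operatorname{Im}\zeta|<2\delta$. The lower value of $\mathcal K$ plus $J^-$ equals its upper value minus $J^+$, so this common function is wide. The lower and upper potentials are therefore
$$U^-=k^2-2(\eta'-\eta b)^-+\text{wide},\qquad U^+=k^2+2(\eta'-\eta b)^++\text{wide}.$$
They differ by $J$, so (2.1) reduces to its first equation. In Fourier coefficients this reads
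$$i\,(|\nu|-2k-E_r)\,\eta_\nu=\big(-\eta^2-2(\eta b)^-+\text{wide}\big)_\nu. \tag{4.2}$$

Suppose $|\varepsilon|>\rho/4$. We have $2k\in(2\pi/c_e)\mathbb Z$ and $3\nmid c_e$, so the factors on the left are bounded away from zero. Dividing a wide function by them gives norm $O(\delta_0+1/k)$, because its coefficients with $|\nu|>k$ are exponentially small. Solving (4.2) for the left side thus defines a holomorphic map of $\eta$, with image of norm $O(\delta_1^2+\delta_0+1/k)$. Choose $\delta_1$ small, then $\delta_0$ small, then $k$ large. We obtain a unique solution.

*Step 2: choosing $a$ and $E_P$.* Fix a point $\zeta_e$ at height $T/2$ in each cylinder. We impose two sets of conditions.

- At $E=0$, the entry $M_{12}$ based at $\zeta_e$ vanishes.
- For each $P$, the sum of $i\oint y\,d\zeta-kc_e$ over the three adjacent rings equals $\pi c_P/3$. This number lies in $2\pi\mathbb Z$.

By Lemma 2.4 and (2.1), up to errors $O(1/k)$ these say
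$$\sin(a_e/2)=0,\qquad (a_P+E_Pu_P)/2=\pi c_P/3.$$
So they have a unique solution, holomorphic in $(s,u,\varepsilon)$. It has $a=O(1/k)$ and $1/E_P=Tu_P/2c_P+O(1/k)$.

At $E=E_P$, each of the three matrices $M$ is approximately a rotation through an angle $E_Pu_e/2$. This angle is near $2\pi/3$ modulo $2\pi$. So each $M$ has a recessive eigensolution, and the solution defining the ring is its other eigensolution. The three recessive lines are distinct by Lemma 4.3, and their eigenvalues have product $1$. The remark after (2.3) gives property 4.

*Step 3: property 3 for $|\varepsilon|>\rho/4$.* Put $E=0$, so that all the Darboux transformations are invertible.

We first check that a recessive solution $\chi$, descending vertically, remains recessive on crossing a ring. By (2.1), on the ring $\tilde y=i(k+v/2)+O(1/k)$, with $v$ evaluated at $E_r$. Lemma 2.4(2) then gives $\chi'/\chi-\tilde y=-iE_rR_u/2+O(1/k)$. By (2.2),
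$$\frac{\psi'}{\psi}=y+\frac{E_rQ}{\chi'/\chi-\tilde y}=ik+O(1),\qquad |\psi/\chi|\asymp k^{-1/2}.$$
The same holds for ascent, with $\zeta$ replaced by $-\zeta$.

Join the midpoint of an edge at the bottom of cylinder $e$ to one at the top by a monotone path, vertical near $\zeta_e$ and near the rings. Along it we obtain solutions $\psi_\pm$ with logarithmic derivatives $\pm ik+O(1)$ and $\psi_\pm(\zeta_e)=1$. The ratio $|\psi_-/\psi_+|$ is at most $e^{-kT/2}$ at the bottom, and its inverse is at most $e^{-kT/2}$ at the top.

By Step 2, $\psi_+-\psi_-$ is an eigensolution of $M$, with eigenvalue $\mu_e=1+O(1/k)$. It is recessive from the point of view of both adjacent pants. Put $m=\max_e|\mu_e-1|$.

Apply (2.3) to these eigensolutions. By Lemma 4.3, its normalisation makes $|C_1|,|C_2|,|C_3|$ comparable. Also $\operatorname{Re}S_j$ is bounded on the theta graph. Hence $M-1=O(m)$ at both ends of the path, in the coordinates $(\psi,\psi'/k)$. Write
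$$M\psi_+=\alpha\psi_++\beta\psi_-,\qquad M\psi_-=\gamma\psi_++\alpha'\psi_-.$$
The estimate at the bottom gives $\gamma=O(me^{-kT/2})$, and the estimate at the top gives the same bound for $\beta$. The eigenvector equation gives $\alpha=\mu_e+\gamma$ and $\alpha'=\mu_e+\beta$. So $\det M=1$ becomes
$$\mu_e^2-1=-\mu_e(\beta+\gamma).$$
Thus $m=O(me^{-kT/2})$, and so $m=0$. By (2.3), $M=1$ on the pants, and hence on all pieces.

*Step 4: extension to small $\varepsilon$.* As $\varepsilon\to0$, only the equations (4.2) with $\nu=\pm2k$ on the four middle rings degenerate. We replace them by others.

For $|E|=\rho$, seek solutions $-i(k+E/2)+\alpha^E$ and $i(k+E/2)+\beta^E$ of the Riccati equations with potentials $U^-+EQ$ and $U^++EQ$ respectively. The equations are
$$i(\nu-2k-E)\,\alpha^E_\nu=\big(-(\alpha^E)^2+2(\eta'-\eta b)^-+\text{wide}\big)_\nu,$$
$$i(\nu+2k+E)\,\beta^E_\nu=\big(-(\beta^E)^2-2(\eta'-\eta b)^++\text{wide}\big)_\nu.$$
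After division, the terms containing $\eta'$ have norm at most $2\|\eta\|$. So, for suitably small $\delta_1$ and $\delta_0$, there are unique solutions of norm less than $4\delta_1$, holomorphic in $\eta$.

The middle terms on the right do not contribute to $\alpha^E_{2k}$ or $\beta^E_{-2k}$. These two modes therefore have norm $O(\delta_1^2+\delta_0+1/k)$. Our replacement equations are
$$\eta_{2k}=\frac1{2\pi i}\oint_{|E|=\rho}\frac{\alpha^E_{2k}\,dE}{E-\varepsilon},\qquad \eta_{-2k}=-b_{-2k}-\frac1{2\pi i}\oint_{|E|=\rho}\frac{\beta^E_{-2k}\,dE}{E-\varepsilon}. \tag{4.3}$$
The modified system satisfies the bounds of Step 1 for all $|\varepsilon|<\rho/2$. With the conditions of Step 2, it has a unique solution, holomorphic on the whole polydisc.

For $|\varepsilon|>\rho/4$, the solution of the original system also solves the modified one. Indeed, by Step 3 and Lemma 4.4, the lower $y_E^-$ and the upper $y^+_E$ are holomorphic on $|E|\le\rho$. Comparing eigenvalues identifies them with the Riccati solutions above on $|E|=\rho$, and with $y$ and $\tilde y$ at $E=\varepsilon$. So (4.3) is Cauchy's formula.

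The two solutions therefore agree for $|\varepsilon|>\rho/4$. By the identity theorem, (4.2) and property 3 hold on the whole polydisc. Properties 1, 2 and 4 follow as before. ∎

### 4.4. The holonomy

For $|E|<\rho$, Lemma 4.4 provides recessive eigensolutions on each pair of pants, holomorphic in all parameters. Their lines are distinct by Lemma 4.3. Let $e^{i\theta_e}$ be their eigenvalues. For $E\ne\varepsilon$, let $t_e$ be the twists (2.4), computed through the Darboux transformations.

**Lemma 4.6.** *We have*
$$\theta_e=\tfrac12E\hat u_e,\qquad t_e=k^6e^{-2kT+2iks_e}(E-\varepsilon)^{-4}e^{I_e}.$$
*Here $\hat u$ and $I$ are holomorphic in $(s,u,\varepsilon,E)$, $\hat u=u+O(1/k)$, $I$ is uniformly bounded, and*
$$\partial_EI_e\big|_{E=0}=iB_e(R_u)+\frac T2\Big(\frac{u_P}{c_P}+\frac{u_{P'}}{c_{P'}}\Big)+O(1/k).$$

*Proof.* The statement about $\theta_e$ follows from Lemma 4.4.

Follow the bottom eigensolution $\varphi_1$ up $\gamma_e$. At each ring, (2.2) takes it to the recessive eigensolution of the next piece. This holds for generic $E$ by comparing eigenvalues, and for all $E$ by continuity. Its value is multiplied by $(2ik+O(1))/\sqrt Q$, and all Wronskians are multiplied by $E-E_r$. Inserting Lemmas 2.4 and 4.3 in (2.4) gives
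$$t_e\prod_{r=1}^6(E-E_r)=C\,k^6\prod_{r=1}^6R_u(\zeta_r)^{-1}\exp\Big(i\int_{\gamma_e}(2k+v_0+ER_u)\,d\zeta\Big)\,(1+O(1/k)).$$
Here the $\zeta_r$ are the crossing points, and $C\ne0$ is a constant of fixed modulus. Now use $\operatorname{Im}\int_{\gamma_e}d\zeta=T+\operatorname{Im}s_e$ and Proposition 4.5(4), and absorb a constant phase into $I_e$. ∎

We next describe the unitary representations that we wish to match. Identify $\mathbb R^3$ with the traceless Hermitian matrices. For real $(x,u)$ near $(0,c)$, we seek unit vectors $n_{P,e}$ such that at each vertex the three matrices $\exp(\frac i2xu_en_{P,e})$ have product $1$.

After taking the logarithm and dividing by $x$, this equation becomes $\sum u_en_{P,e}=0$ at $x=0$. It is submersive at the solution (3.1). So it has a real-analytic solution with $n_{P,e}(0,u)=F_{P,e}(u)/u_e$.

Glue the pants by rotations taking $n_{P',e}$ to $-n_{P,e}$, chosen analytically and equal to the identity at $x=0$. This gives an $SO(3)$-representation, which is trivial when $x=0$. Write its twists, computed with the $+1$-eigenlines of the $n_{P,e}$, as $\exp L_e(x,u)$. Extend $L$ holomorphically near $(0,c)$. Composing a gluing with a rotation through $\alpha$ about its axis multiplies the twist by $e^{\pm i\alpha}$.

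The modulus of a twist depends only on the angles between the vectors $n_{P,e}$ at each vertex. By the spherical law of cosines, these angles are even in $x$. Hence
$$\operatorname{Re}\partial_xL_e(0,u)=0\quad\text{for real } u. \tag{4.4}$$

### 4.5. Solving the periodicity conditions

Let $\Lambda$ be the algebra of Laurent series with $\sum2^{|n|}|f_n|<\infty$, and $\Lambda^+$ the subalgebra of power series. Let $(\tau,p)$ be real and lie in a small ball about $(0,c)$ in the slice of Lemma 4.2. Define $w>0$ by $w^4=k^6e^{-2k(T+\tau)}$, so that $w\to0$ as $k\to\infty$. Substitute
$$E=iw(\lambda-\lambda^{-1}),\qquad \varepsilon=iw\lambda,\qquad s=i\tau\mathbf 1+\frac{\sigma(\lambda)}{2ik},\qquad u=u(\lambda),$$
where $\sigma$ and $u$ have entries in $\Lambda^+$.

Then $E$ is real on the unit circle and vanishes at $\lambda=\pm1$, while $E-\varepsilon=-iw/\lambda$. By Lemma 4.6,
$$t_e=\lambda^4e^{N_e}e^{L_e(E,\hat u)},\qquad N=\sigma+I-L(E,\hat u).$$
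We shall solve
$$\operatorname{Im}\hat u=0\ \text{ and }\ \operatorname{Re}N=0\ \text{ on }|\lambda|=1,\qquad N(\pm1)=0. \tag{4.5}$$

First choose constants $u_0,\sigma_0$ such that $\hat u=p$ and $N=0$ when $E=\varepsilon=0$. They exist by the contraction principle, since $\hat u-u$ and $\partial I/\partial\sigma$ are $O(1/k)$, while $I$ and $\partial I/\partial u$ are bounded. We have $u_0=p+O(1/k)$ and $\sigma_0=O(1)$.

Put $u=u_0+wu_1$ and $\sigma=\sigma_0+w\sigma_1$, with $(u_1,\sigma_1)$ in a fixed large ball. Taylor's formula and Cauchy's estimates give
$$\frac{\hat u-p}{w}=u_1+o(1),\qquad \frac Nw=\sigma_1+\mathsf Au_1+\lambda\mathsf b+i\lambda^{-1}\mathcal G+o(1).$$
Here $\mathsf A$, $\mathsf b$ and $\mathcal G=\partial_xL-\partial_EI$ are bounded and independent of $\lambda$. The errors tend to zero in $\Lambda$, together with their derivatives in $(u_1,\sigma_1)$, uniformly in $(\tau,p)$. By Lemma 4.6 and (4.4),
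$$\operatorname{Re}\mathcal G=G(\tau,p)+o(1).$$

Impose the conditions $\operatorname{Im}\hat u=0$ and $\operatorname{Re}N=0$ on the circle, together with two normalisations: $\operatorname{Re}\hat u$ has mean $p$, and $\operatorname{Im}(N(1)+N(-1))=0$. An element of $\Lambda^+$ is determined by its real or imaginary part on the circle and one real constant. So the linear part of this system is triangular, with uniformly bounded inverse. The contraction principle gives a solution, continuous in $(\tau,p)$, with $u_1=o(1)$ and
$$N/w=i\big(\lambda^{-1}\mathcal G+\lambda\overline{\mathcal G}\big)+o(1).$$
In particular $N(1)=-N(-1)$ is purely imaginary, and
$$\frac{N(1)}{2iw}=G(\tau,p)+o(1).$$
By Lemma 4.2 and Brouwer degree, for large $k$ this vanishes at some $(\tau_k,p_k)$ tending to $(0,c)$. We have solved (4.5).

For $|\lambda|=1$ and $\lambda\ne\pm1$, our holonomy now has the same eigenvalues and twists as a unitary representation. This is the one of Section 4.4 at $(x,u)=(E,\hat u)$, with each gluing rotated through the angle $4\arg\lambda+N_e/i$. By Section 2.3 the two are conjugate.

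The conjugating element is fixed by matching the three lines in one pair of pants. So it is real-analytic on the whole circle, and by continuity it conjugates the representations at $\lambda=\pm1$ as well. There the unitary representation is trivial.

Along the upper semicircle, the pants matrices stay near the identity. Each gluing is, up to a small closed deformation, a rotation through an angle running from $0$ to $4\pi$. All these closed paths are null-homotopic in $SO(3)$. Thus Conditions 2.2 hold.

### 4.6. The holomorphic family

It remains to show that these connections form a holomorphic family on $X=X_{s(0)}$. All the data, and also $\lambda E$, are holomorphic near the closed unit disc.

Use the components $(\psi,\lambda\psi')$ on the pants and on the second and fourth annuli. Use $(\psi,\psi')$ on the other annuli. In both cases the connection form has a simple pole at $\lambda=0$, with nilpotent residue. In the first case the nonzero entry of the residue is $1$, even at the zeros of $q$. In the second it is a nonzero multiple of $Q$, which does not vanish on the annuli. Changes of coordinate are holomorphic and invertible in $\lambda$.

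We check the transitions in turn.

*The middle rings.* By (2.2), up to invertible holomorphic factors, the transition at a ring is
$$(\psi,\chi)\mapsto\big(\chi,\ \lambda(E-E_r)\psi\big)\qquad\text{or}\qquad(\psi,\lambda\chi)\mapsto\lambda^{-1}\big(\lambda\chi,\ \lambda(E-E_r)\psi\big).$$
Scalar factors are irrelevant in $PGL_2(\mathbb C)$. On the middle rings $\lambda(E-E_r)=-iw$, so these transitions are holomorphic and invertible.

*The rings next to a pair of pants.* By Rouché's theorem, $\lambda(E-E_P)$ has exactly one zero $\lambda_P$ in the closed disc. It is simple, and $0<|\lambda_P|<1$. At $\lambda_P$ the connection on $P$ has the invariant line of Proposition 4.5(4).

Locally on $P$, choose holomorphic components in which this line is the first axis at $\lambda_P$. Multiply the first component by $\lambda-\lambda_P$. Invariance of the line means that the lower left entry of the connection form vanishes at $\lambda_P$, so the new connection form is still holomorphic there. Different local choices are related by invertible holomorphic gauge transformations.

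On the adjacent rings the line is $\{\chi=0\}$ or $\{\chi'=\tilde y\chi\}$. The displayed formulas then show that the new transitions are holomorphic and invertible up to a scalar. The modification is invertible at $\lambda=0$ and on the unit circle. So it affects neither the conditions on the residue nor the periodicity conditions.

*The translations.* The top of each cylinder is attached using the translation $s_e(\lambda)$. Attach it instead using $s_e(0)$, composed with parallel transport along the segment between the two positions. This segment has length $O(\lambda)$ and the connection has a simple pole, so the transport is holomorphic and invertible at $\lambda=0$. The holonomy is unchanged.

We have a holomorphic family on $X$ satisfying Conditions 2.2. By Lemma 2.3, $X$ admits a conformal minimal immersion into $S^3$. Since $s(0)=i\tau_k\mathbf 1+O(1/k)\to0$, these surfaces converge to $X_0$ as $k\to\infty$. This proves Theorem 3.4, and with it Theorem 3.1. ∎
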